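\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\text{\rm Ric}}
\newcommand{\Rm}{\text{\rm Rm}}
\newcommand{\tr}{\text{\rm tr}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}

\begin{document}

\title[Cylindrical Ricci flows in high dimensions]{Nonnegative curvature of cylindrical Ricci flows in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Fix $k \geq 1$, and let $n$ be sufficiently large. We show that every ancient solution to the Ricci flow whose tangent flow at infinity is the round cylinder $\mathbb{R}^k \times S^{n-k}$ has nonnegative curvature operator, and is therefore a $\kappa$-solution. No curvature sign, symmetry, or topology is prescribed. We also obtain a pinching estimate of Hamilton-Ivey type in a neighborhood of every singularity modeled on this cylinder.
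\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with singularity models for the Ricci flow which look like a round cylinder on large scales. Our point of departure is the following characterization of the Bryant soliton:

\begin{theorem}[S.~Brendle \cite{Brendle}]
\label{brendle}
In dimension $n \geq 4$, a steady gradient Ricci soliton with positive sectional curvature which is asymptotic to $\mathbb{R} \times S^{n-1}$ is homothetic to the Bryant soliton.
\end{theorem}

In dimension $3$, the Hamilton-Ivey estimate forces every singularity model to have nonnegative curvature. In higher dimensions, the sign of the curvature is a hypothesis, and it is not known to hold at a general cylindrical singularity. Here we show that it follows from the cylindrical asymptotics, for each of the cylinders $\mathbb{R}^k \times S^{n-k}$, provided that $n$ is large compared to $k$.

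All Ricci flows in this paper are connected and complete, with bounded curvature on compact time intervals. We put $m=n-k$ and
\[\overline{g}(t) = g_{\mathbb{R}^k} + 2(m-1) \, |t| \, g_{S^m}, \qquad t<0.\]
The Gaussian measure on this cylinder has entropy $\overline{\NN} = \log \big ( |S^m| \, (\frac{m-1}{2\pi e})^{m/2} \big )$. We write $\NN_y(\tau)$ for the Nash entropy based at a point $y$ in space-time (see Section \ref{regularity}).

\begin{definition}
We say that $y$ is $\varepsilon$-cylindrical if, after moving $y$ to time $0$ and rescaling, the flow is defined on $[-\varepsilon^{-1},0]$ and there is an embedding $\Phi: B^k(\varepsilon^{-1}) \times S^m \to M$ with the following properties: \\
(i) $\Phi^* g(t)$ is $\varepsilon$-close to $\overline{g}(t)$ in $C^{[1/\varepsilon]}$ for $t \in [-\varepsilon^{-1},-\varepsilon]$. \\
(ii) At time $-1$, the conjugate heat kernel based at $y$ gives mass at least $\frac{1}{2}$ to $\Phi(B^k(10n) \times S^m)$. \\
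(iii) $\NN_y(\varepsilon^{-1}) \geq \overline{\NN} - \varepsilon$.
\end{definition}

The definition refers to one scale only. The curvature at $y$ may be arbitrarily large compared to that scale, and $y$ may lie in a cap about which nothing is assumed.

\begin{theorem}
\label{main.theorem}
There is an absolute constant $N$ with the following property. Let $k \geq 1$, $n \geq (2k)^N$, and $\gamma>0$. If $\varepsilon = \varepsilon(n,\gamma)>0$ is sufficiently small, then $R>0$ and $\Rm \geq -\gamma R$ at every $\varepsilon$-cylindrical point of an $n$-dimensional Ricci flow.
\end{theorem}

Here $\Rm$ is the curvature operator. A conjugate heat flow is said to have the cylinder as a tangent flow if, along some sequence of scales, the rescaled metrics and measures converge smoothly on compact sets to $\overline{g}(t)$ and its Gaussian measure. By \cite{Bamler2}, this holds whenever a tangent flow in the sense of Bamler is the cylinder. Theorem \ref{main.theorem} has two consequences.

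\begin{theorem}
\label{ancient}
Let $n \geq (2k)^N$. An ancient solution to the Ricci flow which has $\mathbb{R}^k \times S^{n-k}$ as a tangent flow at infinity has nonnegative curvature operator, and is a $\kappa$-solution.
\end{theorem}

In particular, this applies to steady gradient Ricci solitons with bounded curvature.

\begin{theorem}
\label{singularity}
Let $n \geq (2k)^N$, and let $g(t)$, $t \in [0,t_*)$, be a Ricci flow on a closed manifold. Let $\nu_t$ be a limit of conjugate heat kernels based at times tending to $t_*$, and suppose that $\nu_t$ has $\mathbb{R}^k \times S^{n-k}$ as a tangent flow at time $t_*$. Given $\gamma>0$, there exists $r>0$ such that $\Rm \geq -\gamma R$ at every point $(x,t)$, $t>t_*-r^2$, whose conjugate heat kernel at time $t_*-r^2$ has $1$-Wasserstein distance less than $r$ from $\nu_{t_*-r^2}$.
\end{theorem}

Thus, every smooth blow-up limit taken at points converging to such a singularity has nonnegative curvature operator. This is a counterpart of the mean convex neighborhood theorem for mean curvature flow \cite{CHHW}, \cite{Bamler-Lai-MCF}.

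Let us compare these results with earlier work. Ancient solutions with cylindrical asymptotics have been classified under curvature assumptions in \cite{Brendle-Naff}, \cite{BDNS}, \cite{Hebbar} for $k=1$; see also \cite{Deng}, \cite{Fang} for steady solitons in dimension $4$. Chan and Lai \cite{Chan-Lai} recently removed the curvature assumption from Theorem \ref{brendle}. Their proof uses the soliton equation and the conformal flatness of the Bryant soliton, and is specific to $k=1$. For general $k$, Bamler and Lai \cite{Bamler-Lai} determined the asymptotics in the cylindrical region with no curvature assumption, and classified the $\kappa$-solutions with dominant linear mode. Theorem \ref{ancient} supplies the curvature hypothesis in their classification when $n$ is large. It covers the case of a dominant quadratic mode as well, which includes the ovals of \cite{Bamler-Lai} and the flying wings of \cite{Lai}. The sphere cannot be replaced by a space form, in view of Appleton's solitons \cite{Appleton}.

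Our method says nothing in low dimensions; in particular, the case of $\mathbb{R}^2 \times S^2$ remains open. We do not compute $N$, and we do not classify the $\kappa$-solutions in Theorem \ref{ancient}.

The proof does not compare the flow with a model solution. It rests on the fact that, by Stirling's formula,
\begin{equation}
\label{omega}
\overline{\NN} \to -\omega \quad \text{as } m \to \infty, \qquad \omega := \tfrac{1}{2} \, (1-\log 2).
\end{equation}
In Section \ref{entropy}, we show that a flow which is almost Einstein along a heat kernel spends almost all of this entropy on the scales where its scalar curvature becomes visible. Almost none is left for smaller scales. In Section \ref{regularity}, we show that small entropy implies a curvature bound which is independent of the dimension. Together, these facts allow us to propagate a pinching condition from large scales to small scales (Sections \ref{propagation} and \ref{cylindrical}). Finally, we improve the pinching condition to nonnegative curvature.

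Regularity theorems for the Nash entropy, with constants depending on $n$, are due to Hein and Naber \cite{Hein-Naber} and Bamler \cite{Bamler1}. Our pinching cone is of the type introduced by Huisken \cite{Huisken}; B\"ohm and Wilking have announced related invariant cones in high dimensions. The last step uses the linear transformations of B\"ohm and Wilking \cite{Bohm-Wilking}, and a continuity argument in the spirit of \cite{BHS}.

\section{The regularity estimate}
\label{regularity}

Let $\square = \partial_t - \Delta$. Given a point $y$ at time $t_y$, let
\[\nu_y^\tau = (4\pi\tau)^{-\frac{n}{2}} \, e^{-f} \, d\text{\rm vol}_{g(t_y-\tau)}\]
be the conjugate heat kernel based at $y$. We denote integration against $\nu_y^\tau$ by $\EE$, so that $\frac{d}{d\tau} \EE v = -\EE \, \square v$. Let $X_\tau$ be the Brownian motion in space-time which starts at $y$ and runs backward in time. It has generator $-\square$ and law $\nu_y^\tau$. Hence, $v(X_\tau)$ is a supermartingale if $\square v \geq 0$. We put
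\begin{align*}
T &= \Ric + D^2 f - \frac{g}{2\tau}, & w &= \tau \, (2\Delta f - |\nabla f|^2 + R) + f - n, \\
\NN_y(\tau) &= \EE f - \frac{n}{2}, & \WW_y(\tau) &= \EE w, \qquad \rho_y(\tau) = \frac{2\tau}{n} \, \EE R.
\end{align*}
We will use the following facts. The first is due to Perelman \cite{Perelman}, the second to Hein and Naber \cite{Hein-Naber}, and the others to Bamler \cite{Bamler1}. For noncompact manifolds, see the appendix of \cite{Bamler3}.

\begin{itemize}
\item[(H1)] $w \leq 0$, $\WW = (\tau \NN)'$, and $\WW' = -2\tau \, \EE |T|^2$. The functions $\WW \leq \NN \leq 0$ are nonincreasing.
\item[(H2)] $\text{\rm Var}(v) \leq 2\tau \, \EE |\nabla v|^2$. If $\EE v^2=1$, then $\EE (v^2 \log v^2) \leq 4\tau \, \EE |\nabla v|^2$.
\item[(H3)] If $v \geq 0$, $\square v \leq 0$, and $7\tau \leq L$, then $\|v\|_{L^8(\nu_y^\tau)} \leq \|v\|_{L^2(\nu_y^L)}$.
\item[(H4)] $\iint d^2 \, d\nu_y^\tau \, d\nu_y^\tau \leq 5n\tau$. The $1$-Wasserstein distance between two conjugate heat flows is nondecreasing in $t$.
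\item[(H5)] If $\tau R \geq -1$ on $[t_y-\tau,t_y]$, then $f \geq \NN_y(\tau) - C(n)$.
\item[(H6)] Let $s<t \leq \min\{t_y,t_z\}$, and assume that $(t-s) R \geq -1$ at time $s$. If the kernels based at $y$ and $z$ have $1$-Wasserstein distance $d$ at time $t$, then
\[\NN_z(t_z-s) \geq \NN_y(t_y-s) - \frac{n \, d}{\sqrt{t-s}} - \frac{n}{2} \log \frac{t_z-s}{t-s}.\]
\end{itemize}

Note that
\begin{equation}
\label{fisher}
\WW - \NN = \tau \, \EE |\nabla f|^2 - \frac{n}{2} \, (1-\rho).
\end{equation}
In particular, $\rho \leq 1$. Moreover, a solution of $\square v=0$ with $|v| \leq 1$ at time $s$ satisfies $|\nabla v|^2 \leq \frac{1}{2(t-s)}$. The functions that we integrate by parts grow at most polynomially, together with their derivatives, so that there are no contributions from infinity.

The norm of a tensor is always the square root of the sum of the squares of its components. A contraction of one tensor with another then has norm at most the product of the norms. We call a constant absolute if it is independent of $n$ and $k$.

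\begin{proposition}
\label{eps.reg}
There is an absolute constant $\varepsilon_0 \in (0,\frac{1}{2})$ with the following property. Suppose that the flow is defined on $[t_0-2B^{-1},0]$. Let $\varphi \leq 1$ be a smooth function on $M \times [t_0,0]$ such that $|\nabla \varphi|^2 + |\square \varphi| \leq B$, and $\varphi \leq 0$ at time $t_0$. If $\NN_y(B^{-1}) \geq -\varepsilon_0$ whenever $\varphi(y)>0$, then $\varphi_+^2 \, |\Rm| \leq B$.
\end{proposition}

\textbf{Proof.}
In this proof, $c$ and $C$ are absolute constants. If the estimate fails, we pick a point $y$ at which $\varphi_+^2 \, |\Rm|$ exceeds both $B$ and half of its supremum. We move $y$ to time $0$, rescale so that $|\Rm|(y)=1$, and put $\psi = \varphi/\varphi(y)$. Then $|\nabla \psi| \leq 1$, $|\square \psi| \leq 1$, $\NN_y(1) \geq -\varepsilon_0$, and $|\Rm| \leq 8$ on $\{\psi \geq \frac{1}{2}\}$. Since $\psi$ is initially nonpositive and $\psi(y)=1$, the maximum principle shows that $\psi$ is defined on all of $[-1,0]$.

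\textit{Step 1:} We claim that there is an absolute constant $\tau_0 \in (0,\frac{1}{8})$ with the following property. Let $z$ be a point with $t_z \geq -\frac{1}{4}$, $\psi(z) \geq \frac{7}{8}$, and $|\Rm|(z) \geq \frac{1}{2}$. For each $\tau \leq \tau_0$, the Brownian motion from $z$ satisfies
\begin{equation}
\label{persist}
\psi(X_\tau) \geq \psi(z) - \tfrac{1}{8}, \qquad |\Rm|(X_\tau) \geq \tfrac{1}{2} \, |\Rm|(z)
\end{equation}
with probability at least $c$. To see this, stop $X$ when $\psi$ has dropped by $\frac{1}{8}$. This happens before $\tau$ with probability at most $C\tau$. Until then, we have $\square |\Rm|^2 \leq 10 \, |\Rm|^3 \leq C$. Hence, the probability $P$ of (\ref{persist}) satisfies $|\Rm|(z)^2 \leq \frac{1}{4} \, |\Rm|(z)^2 + 64 P + C\tau$, and the claim follows.

\textit{Step 2:} For a point $z$, let $\theta = t_z+1$, let $K = K(z;\cdot,-1)$ be the heat kernel, and let
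\[J_z = 2\theta \int \frac{\nabla_z K \otimes \nabla_z K}{K} \, d\text{\rm vol}_{g(-1)}.\]
The solution $\chi$ of the heat equation with values in $T_z M$ and initial data $2\theta \, \nabla_z K/K$ at time $-1$ satisfies $\chi(z)=0$ and $d\chi(z) = J_z$. Let $e(\tau) = \EE |d\chi|^2$, computed with base point $z$. The identities $\square |\chi|^2 = -2 \, |d\chi|^2$ and $\square |d\chi|^2 = -2 \, |D^2 \chi|^2$ give
\[e(0) = \tr \, J_z^2, \qquad e' = 2 \, \EE |D^2 \chi|^2, \qquad \int_0^\theta e(\tau) \, d\tau = \theta \, \tr \, J_z.\]
The same computation for the components of $\chi$ shows that $J_z^2 \leq J_z$, so $0 \leq J_z \leq I$. Since $e$ is nondecreasing, we obtain
\begin{equation}
\label{hessian}
e(\theta/2) - e(0) \leq 2 \, \tr(J_z-J_z^2) \leq 2 \, \tr(I-J_z).
\end{equation}
On the other hand, differentiating $\int K \log K$ shows that the function $\NN^*(z) = \NN_z(\theta) \leq 0$ satisfies $-2\theta \, \square \NN^* = \tr(I-J_z)$. Along the Brownian motion from $y$, this gives
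\[\int_0^{\tau_0} \EE \, \tr(I-J_{X_\tau}) \, d\tau \leq -2 \, \NN^*(y) \leq 2\varepsilon_0.\]
Using Step 1, we can therefore fix a point $z$ with
\[t_z \geq -\tau_0, \quad \psi(z) \geq \tfrac{7}{8}, \quad |\Rm|(z) \geq \tfrac{1}{2}, \quad \tr(I-J_z) \leq C\varepsilon_0.\]

\textit{Step 3:} From now on, the base point is $z$. Let $\sigma_1,\hdots,\sigma_n$ be the singular values of $d\chi$. In an evolving orthonormal frame, $d\chi$ solves the heat equation. The convex invariant function $\sum \sigma_i$ is therefore a subsolution, and $\EE \sum \sigma_i \geq \tr \, J_z$. For $\tau \leq 2\tau_0$, it follows from (\ref{hessian}) that
\begin{equation}
\label{singular.values}
\EE \sum (\sigma_i-1)^2 \leq e(\tau) - e(0) + \tr \, (I-J_z)^2 \leq C\varepsilon_0.
\end{equation}
Let $\zeta$ be a cutoff function of $\psi$ which vanishes for $\psi \leq \frac{1}{2}$ and equals $1$ for $\psi \geq \frac{3}{4}$. Since $D^2 \chi$ solves the Lichnerowicz heat equation, we have
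\[\square (\zeta^2 \, |D^2 \chi|^2) \leq -\zeta^2 \, |D^3 \chi|^2 + C \, |D^2 \chi|^2.\]
We integrate over $[0,\tau]$ and average over $\tau \in [\tau_0,2\tau_0]$. By (\ref{hessian}),
\[\int_0^{\tau_0} \EE (\zeta^2 \, |D^3 \chi|^2) \, d\tau \leq C \int_0^{2\tau_0} \EE |D^2 \chi|^2 \, d\tau \leq C\varepsilon_0.\]
The Ricci identity gives $(\min \sigma_i) \, |\Rm| \leq 2 \, |D^3 \chi|$. By Step 1 and (\ref{singular.values}), we have $\zeta=1$ and $|D^3 \chi| \geq \frac{1}{16}$ with probability at least $c-C\varepsilon_0$, for each $\tau \leq \tau_0$. This is impossible if $\varepsilon_0$ is small. \\

\section{The entropy estimate}
\label{entropy}

Let $E$ denote the trace-free Ricci tensor, and let $\omega$ be the constant in (\ref{omega}). The goal of this section is the following lower bound for the production of entropy:

\begin{proposition}
\label{cost}
Given $\varepsilon>0$, there exist $\delta,\eta \in (0,\frac{1}{10})$ and $n_0$ such that the following holds for $n \geq n_0$. Suppose that the flow is defined on $[t_y-8\delta^{-1},t_y]$ and satisfies $R \geq -1$. Assume that: \\
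(i) $\WW_y(7\delta^{-1}) \geq -1$. \\
(ii) $\rho_y(\tau_0) \in [\frac{1}{3},\frac{2}{3}]$ for some $\tau_0 \in [\frac{1}{2},1]$. \\
(iii) With probability at least $1-\eta$, the inequality $|E|^2 \leq \eta \, |\Ric|^2$ holds at $X_\tau$ for all $\tau \in [\delta,\delta^{-1}]$. \\
Then $\WW_y(\delta) - \WW_y(\delta^{-1}) \geq \omega - \varepsilon$.
\end{proposition}

We first record a calculation. For $s>0$, define
\begin{align*}
A_s &= \frac{s\tau}{2(s+\tau)}, & V_s &= s\tau - s^2 \log \Big ( 1+\frac{\tau}{s} \Big ), \\
\mu_s &= \frac{A_s}{V_s} - \frac{A_s}{\tau^2} - \frac{1}{2\tau}, & \lambda_s &= \frac{\tau A_s-V_s}{\tau^2 \, V_s}.
\end{align*}
Then $A_s' = 2\tau^{-2} A_s^2$ and $V_s' = 2A_s$.

\begin{lemma}
\label{integral}
We have $\mu_s \geq 0$ and $\int_0^\infty 2\tau \, (\mu_s^2 + \lambda_s^2 \, V_s) \, d\tau = \omega$.
\end{lemma}

\textbf{Proof.}
By scaling, it suffices to consider $s=1$. The first statement is equivalent to $\log(1+\tau) \geq \frac{2\tau}{2+\tau}$. Using the differential equations for $A_1$ and $V_1$, we see that the integrand is the derivative of
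\[-\frac{\tau A_1}{V_1} - \frac{V_1}{\tau^2} + \frac{1}{2} \log \frac{\tau^2}{(1+\tau) \, V_1} + \frac{1}{2(1+\tau)}.\]
This function tends to $-1+\frac{1}{2} \log 2$ as $\tau \to 0$, and to $-\frac{1}{2}$ as $\tau \to \infty$. \\

For the moment, we fix $\delta$ and assume (i)--(iii). In the remainder of this section, $C$ and $O(\cdot)$ involve constants that depend only on $\delta$, and $o(\cdot)$ refers to the limit $n \to \infty$, $\eta \to 0$. We write $\|v\|^2 = \int_\delta^{1/\delta} \EE |v|^2 \, d\tau$ and $\Delta_f = \Delta - \langle \nabla f,\nabla \cdot \rangle$. By (H1), we have $\|T\| \leq C$.

The function $F = \tau \, (f-\frac{n}{2})$ satisfies
\begin{equation}
\label{identities}
\square F = -w, \qquad \tau \, \tr \, T = w - \tau^{-1} F - \Delta_f F.
\end{equation}
Moreover, the Bianchi identity gives $\nabla w = 2\tau \, (\text{\rm div} \, T - T(\nabla f))$. Let $q$ be the solution of the heat equation which equals $F$ at $\tau=L := 7\delta^{-1}$, and let $r=F-q$. Then
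\begin{align*}
\frac{d}{d\tau} \EE |\nabla r|^2 &= 2 \, \EE |D^2 r|^2 + 2 \, \EE \langle \nabla r,\nabla w \rangle \\
&= 2 \, \EE |D^2 r|^2 - 4\tau \, \EE \langle D^2 r,T \rangle \geq \EE |D^2 r|^2 - 4\tau^2 \, \EE |T|^2.
\end{align*}
Since $r=0$ at $\tau=L$, it follows from (H1) and (H2) that
\begin{equation}
\label{remainder}
\EE |\nabla r|^2 + \text{\rm Var}(r) + \|D^2 r\|^2 \leq C.
\end{equation}
By (\ref{fisher}), we have $\EE |\nabla F|^2 \leq Cn$ at $\tau=L$. Applying (H3) to the subsolution $|\nabla q|$ gives
\begin{equation}
\label{moments}
\EE |\nabla q|^8 \leq C n^4 \qquad \text{for } \tau \leq \delta^{-1}.
\end{equation}
We now define
\[A(\tau) = \frac{1}{n} \, \EE |\nabla q|^2, \qquad V(\tau) = \frac{1}{n} \, \text{\rm Var}(q).\]
Then $A' = \frac{2}{n} \, \EE |D^2 q|^2$, $V'=2A$, and $V(0)=0$. In particular, $\|D^2 q\|^2 \leq Cn$. We will also use the identity
\begin{equation}
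\label{hess.q}
D^2 q = \tfrac{1}{2} \, g - \tau \, \Ric + \tau \, T - D^2 r
\end{equation}
and the Bochner formula
\begin{equation}
\label{bochner}
\EE (\Delta_f q)^2 = \EE |D^2 q|^2 + \EE \, T(\nabla q,\nabla q) + \frac{1}{2\tau} \, \EE |\nabla q|^2.
\end{equation}
They imply that $\|\Ric\|^2 + \|\Delta_f q\|^2 \leq Cn$.

\begin{lemma}
\label{ode}
We have $\| \, |\nabla q|^2 - nA \, \| = o(n)$. Moreover, there exists $s \in [\frac{1}{4},2]$ such that $A-A_s = o(1)$ in $W^{1,1}([\delta,\delta^{-1}])$, and $|V-V_s| \leq \delta^2+o(1)$ on $[\delta,\delta^{-1}]$.
\end{lemma}

\textbf{Proof.}
Let $\sigma$ be the infimum of all $\tau \in [\delta,\delta^{-1}]$ such that $|E|^2 > \eta \, |\Ric|^2$ or $|\nabla q|^2 > n^{3/2}$ at $X_\tau$. We put $\sigma=\delta^{-1}$ if there is no such $\tau$. Since $|\nabla q|^2$ is a submartingale along $X$, the event $\{\sigma<\delta^{-1}\}$ has probability at most $\eta + Cn^{-1/2}$. By optional stopping and (\ref{moments}),
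\[2 \, \EE \int_\sigma^{1/\delta} |D^2 q|^2(X_\tau) \, d\tau \leq \EE \big ( |\nabla q|^2(X_{1/\delta}) \, 1_{\{\sigma<1/\delta\}} \big ) = o(n).\]
By (\ref{moments}), the corresponding integral of $n^{-1} |\nabla q|^4$ is $o(n)$ as well.

Now consider the range $\tau<\sigma$. There, (\ref{hess.q}) shows that the trace-free part of $D^2 q$ is bounded by $\tau \sqrt{\eta} \, |\Ric| + \tau \, |T| + |D^2 r|$, which has norm $o(\sqrt{n})$. As for the trace, we have
\[\Delta q - \tau^{-1} \, |\nabla q|^2 = \Delta_f q + \tau^{-1} \, \langle \nabla r,\nabla q \rangle.\]
In this range, the right hand side has norm $O(n^{3/4})$ by (\ref{remainder}). Combining the two ranges gives
\begin{equation}
\label{umbilic}
\Big \| D^2 q - \frac{|\nabla q|^2}{n\tau} \, g \Big \|^2 = o(n).
\end{equation}
In particular, the operator norm of $D^2 q$, and hence also $\nabla |\nabla q|$, has norm $o(\sqrt{n})$. The first statement now follows from the Poincar\'e inequality for $|\nabla q|$ and (\ref{moments}).

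Substituting this into (\ref{umbilic}), we find that $A' - 2\tau^{-2} A^2 = o(1)$ in $L^1$. By (\ref{fisher}) and (\ref{remainder}),
\[A(\tau_0) = \tfrac{1}{2} \, \tau_0 \, (1-\rho(\tau_0)) + o(1) = A_s(\tau_0)+o(1),\]
where $s = \tau_0 \, (\rho(\tau_0)^{-1}-1) \in [\frac{1}{4},2]$. Since $A$ is bounded, Gronwall's lemma gives the estimate for $A-A_s$. Finally, $A$ is nondecreasing, so $0 \leq V(\delta) \leq 2\delta A(\delta) \leq \delta^2+o(1)$. Since $0 \leq V_s(\delta) \leq \delta^2$, the estimate for $V-V_s$ follows by integration. \\

\textbf{Proof of Proposition \ref{cost}.}
We choose a compact interval $I \subset (0,\infty)$ such that, for all $s \in [\frac{1}{4},2]$, the integral in Lemma \ref{integral} is at least $\omega-\frac{\varepsilon}{2}$ when restricted to $I$. We then take $\delta$ small depending on $I$. Let $\tilde{q} = q - \EE q$, and consider the tensor
\[U = \frac{\mu_s}{n A_s} \, dq \otimes dq + \frac{\lambda_s}{n} \, \tilde{q} \, g.\]
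We estimate $\EE |T|^2$ from below by $2 \, \EE \langle T,U \rangle - \EE |U|^2$.

Since $nA = -\EE (\tilde{q} \, \Delta_f q)$, we have $\EE (\Delta_f q)^2 \geq nA^2/V$. Thus, (\ref{bochner}) gives
\begin{equation}
\label{radial}
\frac{1}{n} \, \EE \, T(\nabla q,\nabla q) \geq \frac{A^2}{V} - \frac{A'}{2} - \frac{A}{2\tau}.
\end{equation}
If $A$ and $V$ are replaced by $A_s$ and $V_s$, the right hand side becomes $\mu_s A_s$. Next, we multiply the second identity in (\ref{identities}) by $\tilde{q}$. Using (\ref{remainder}), we obtain
\begin{equation}
\label{trace}
\frac{1}{n} \, \EE (\tilde{q} \, \tr \, T) = \frac{\tau A-V}{\tau^2} + \frac{\EE (\tilde{q} \, w)}{n\tau} + o(1).
\end{equation}
Moreover,
\[\EE (\tilde{q} \, w) = \frac{d}{d\tau} \EE (\tilde{q} \, r) - 2 \, \EE \langle \nabla q,\nabla r \rangle,\]
and both expectations on the right are $O(\sqrt{n})$. Consequently, the middle term in (\ref{trace}) contributes $o(1)$ when integrated over $I$ against $\tau \lambda_s$. Finally, the mixed term in $\EE |U|^2$ is $O(n^{-1/2})$, so Lemma \ref{ode} gives $\EE |U|^2 = \mu_s^2 + \lambda_s^2 \, V + o(1)$ in $L^1(I)$.

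Since $\mu_s \geq 0$, we may combine (\ref{radial}) and (\ref{trace}) with Lemma \ref{ode}. The result is
\[\int_I 2\tau \, \EE |T|^2 \, d\tau \geq \int_I 2\tau \, (\mu_s^2+\lambda_s^2 \, V_s) \, d\tau - C_I \, \delta^2 - o(1),\]
where $C_I$ depends only on $I$. In view of (H1), it remains to choose $\delta$, and then $\eta$ and $n_0$. \\

\section{Propagation of the pinching condition}
\label{propagation}

Let $W$ denote the Weyl tensor. We define a convex function on the space of algebraic curvature tensors by
\[\mathcal{P} = \sqrt{|E|^2 + \frac{n-2}{2} \, |W|^2} - \sqrt{k+\frac{1}{2}} \; \frac{R}{n},\]
and we put $\mathcal{C} = \{\mathcal{P} \leq 0\}$. The properties of this cone that we need are proved in Proposition \ref{cone} below.

From now on, we fix the absolute constants $\delta$ and $\eta$ given by Proposition \ref{cost} for $\varepsilon = \frac{\varepsilon_0}{2}$. We assume that $n \geq (2k)^N$, where $N$ is a large absolute constant. In particular, $|E|^2 \leq \eta \, |\Ric|^2$ on $\mathcal{C}$, and $\overline{\NN} \geq -\omega-\frac{\varepsilon_0}{4}$.

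To keep track of the set where $\Rm \notin \mathcal{C}$, we use a solution of the scale invariant equation
\begin{equation}
\label{barrier}
\square u = \frac{1}{8} \, R_+ \, (u-\alpha)_+, \qquad \alpha = n^{-10}.
\end{equation}

\begin{proposition}
\label{step}
Suppose that the flow is defined on $[-10\delta^{-1},0]$ and satisfies $R \geq -1$. Let $u \geq 0$ be a bounded solution of (\ref{barrier}), and let $p$ be the solution of the heat equation which equals $\min\{u,1\}$ at time $-\delta$. Assume that: \\
(i) $\Rm \in \mathcal{C}$ at all points with $u<1$ and $t \leq -n^{-1/2}$. \\
(ii) $\WW_z(7\delta^{-1}) \geq -\omega-\frac{\varepsilon_0}{2}$ at all points $z$ with $t_z \geq -\frac{\delta}{2}$ and $p(z) \leq \frac{1}{2}$. \\
If $y$ is a point at time $0$ with $u(y)<1$ and $\rho_y(1)=\frac{1}{2}$, then $\Rm(y) \in \mathcal{C}$.
\end{proposition}

\textbf{Proof.}
All constants in this proof are absolute. We put $\tau_1=n^{-1/2}$.

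\textit{Step 1:} Let $h$ be the solution of the heat equation which equals $\frac{2}{n} R$ at time $-1$. Then $\rho_z(1+t_z) = (1+t_z) \, h(z)$. Hence, $h(y)=\frac{1}{2}$, $|h| \leq 2$ for $t \geq -\frac{1}{2}$, and $|\nabla h| \leq C$ for $t \geq -\frac{1}{4}$. Since $\square R \geq 0$, we have $R \geq \frac{n}{2} \, h$.

We stop the Brownian motion from $y$ when $|h-\frac{1}{2}|$ reaches $\frac{1}{20}$. The martingale $h(X_\tau)$ has quadratic variation at most $C\tau$. Therefore, the motion is stopped before $\tau_1$ with probability at most $2e^{-c\sqrt{n}}$. Until it is stopped, we have $R \geq \frac{n}{5}$, so $e^{n\tau/40} \, (u-\alpha)(X_\tau)$ is a supermartingale. Since $u \geq 0$ and $u(y)<1$, it follows that
\[\EE \min\{u(X_{\tau_1}),1\} \leq \alpha + e^{-\sqrt{n}/40} + 2e^{-c\sqrt{n}} \leq 2\alpha.\]
As $\min\{u,1\}$ is a supersolution, we conclude that $p(y) \leq 2\alpha$. Moreover, by (i), we have $\Rm(X_{\tau_1}) \in \mathcal{C}$ with probability at least $1-2\alpha$.

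\textit{Step 2:} For $t \in [-\frac{\delta}{2},0]$, we define
\[\varphi = 1 - 100 \, \Big ( h-\frac{1}{2} \Big )^2 - \frac{p}{\eta} + \frac{2t}{\delta}.\]
Then $|\nabla \varphi|^2 + |\square \varphi| \leq B$ for an absolute constant $B \geq \delta^{-1}$. Suppose that $\varphi(z)>0$. Then $\rho_z(1+t_z) \in [\frac{1}{3},\frac{2}{3}]$ and $p(z)<\eta$. By the maximal inequality for supermartingales, the Brownian motion from $z$ meets $\{u \geq 1\}$ at a time $t \leq -\delta$ with probability at most $p(z)$. In view of (i) and (ii), Proposition \ref{cost} applies at $z$. It gives
\[\NN_z(\delta) \geq \WW_z(\delta) \geq \WW_z(\delta^{-1}) + \omega - \frac{\varepsilon_0}{2} \geq -\varepsilon_0.\]
By Proposition \ref{eps.reg}, we have $|\Rm| \leq 16B$ on $\{\varphi \geq \frac{1}{4}\}$.

\textit{Step 3:} We now stop the Brownian motion from $y$ when $|h-\frac{1}{2}|$ reaches $\frac{1}{20}$ or $p$ reaches $\frac{\eta}{4}$. By Step 1, this happens before $\tau_1$ with probability at most $C\alpha$. Until then, we have $\varphi \geq \frac{1}{4}$, hence $|\Rm| \leq 16B$ and $R \geq \frac{n}{5}$. Since $\mathcal{P}$ is convex, Proposition \ref{cone} shows that the function
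\[v = \big ( \mathcal{P}(\Rm) + n^{-3} \, (t+\tau_1) \big )_+\]
satisfies $\square v \leq \sqrt{n} \, v$ in this region. Moreover, $v \leq C\sqrt{n}$ there, and $v(X_{\tau_1})=0$ with probability at least $1-2\alpha$. Consequently,
\[\mathcal{P}(\Rm(y)) + n^{-7/2} \leq v(y) \leq C \sqrt{n} \, \alpha < n^{-7/2}.\]
Thus, $\Rm(y) \in \mathcal{C}$. \\

\section{Analysis of cylindrical points}
\label{cylindrical}

In this section and the next, $n$ and $k$ are fixed, and constants may depend on them. We consider a sequence of flows with $\varepsilon_i$-cylindrical points $y_i$, where $\varepsilon_i \to 0$. The flows are normalized as in the definition. On each bounded time interval, the maximum principle gives $R \geq -o(1)$. Let $\Omega_\Lambda$ denote the image of $B^k(\Lambda) \times S^m$ in the $i$-th manifold.

We say that a sequence of points $z_i$ with $t_{z_i} \leq 1$ is tied to $y_i$ if the conjugate heat kernel based at $z_i$ gives mass at least $\frac{1}{2}$ to $\Omega_\Lambda$ at some time $s_i \leq t_{z_i}$. Here, $\Lambda$ is independent of $i$, and $s_i$ lies in a fixed compact subset of $(-\infty,0)$. For example, $y_i$ is tied to itself.

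\begin{lemma}
\label{tied}
Suppose that $z_i$ is tied to $y_i$. Then: \\
(i) Given $\gamma>0$ and a compact interval $I \subset (-\infty,0)$, there exists $\Lambda$ such that, for $i$ large, the kernel based at $z_i$ gives mass at least $1-\gamma$ to $\Omega_\Lambda$ at all times $t \in I$ with $t \leq t_{z_i}$. \\
(ii) For each $\tau>0$, we have $\NN_{z_i}(\tau) \geq \WW_{z_i}(\tau) \geq \overline{\NN}-o(1)$. \\
(iii) $z_i$ is $\varepsilon_i'$-cylindrical, where $\varepsilon_i' \to 0$.
\end{lemma}

\textbf{Proof.}
We may assume that $s_i \in I$. For $i$ large, there is a cutoff function $\zeta$ which equals $1$ on $\Omega_\Lambda$, is supported in $\Omega_{2\Lambda}$, and satisfies $|\square \zeta| \leq C\Lambda^{-2}$ for $t \in I$. If $\Lambda$ is large, the integral of $\zeta$ against the kernel varies by less than $\frac{1}{4}$ on $I$. Hence, $\Omega_{2\Lambda}$ has mass at least $\frac{1}{4}$ at all the times in question, and (i) follows from (H4).

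By (i) and (H4), the kernels based at $y_i$ and $z_i$ have bounded Wasserstein distance at a fixed negative time. Using (H6) with $s$ very negative and the monotonicity of $\NN$, we obtain $\NN_{z_i}(L) \geq \overline{\NN}-o(1)$ for each $L$. Since $\tau \NN$ is concave, we have $\WW(\tau) \geq \frac{L}{L-\tau} \, \NN(L)$ for $L>\tau$. This gives (ii).

Finally, fix $\varepsilon>0$, move $z_i$ to time $0$, and rescale the flow by a large factor $L^{-1}$. The shift in time is $O(L^{-1})$ after rescaling, so the metric is still $\varepsilon$-close to $\overline{g}(t)$ for $t \in [-\varepsilon^{-1},-\varepsilon]$ if $i$ is large. By (H4), the kernel at the new time $-1$ gives mass at least $\frac{1}{2}$ to a ball of radius $\sqrt{10n}$. By (i), this ball stays in a bounded region, so we may center the embedding there. Together with (ii), this shows that $z_i$ is $\varepsilon$-cylindrical for $i$ large. \\

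Let $t_0=-50\delta^{-1}$. At time $t_0$, we choose a smooth function with values in $[0,2]$ which vanishes on $\Omega_\Lambda$ and equals $2$ outside $\Omega_{2\Lambda}$. Let $u$ be the solution of (\ref{barrier}) with these initial data, and let $u_0 \leq u$ be the corresponding solution of the heat equation. Both are bounded on $[t_0,0]$. Every sequence of points in $\{u_0 \leq 1\}$ is tied to $y_i$.

\begin{lemma}
\label{small}
We can fix $\Lambda$ so that $u(y_i) \leq \frac{1}{2}$ for $i$ large.
\end{lemma}

\textbf{Proof.}
We integrate against the kernel based at $y_i$, so that $\tau=-t$. Let $v=(u-\alpha)_+$, $I = \EE v^2$, and $D = \EE |\nabla v|^2$. An integration by parts gives
\[\EE \big ( v^2 \, (2\Delta f-|\nabla f|^2) \big ) = \EE \big ( v^2 \, |\nabla f|^2 - 4v \, \langle \nabla v,\nabla f \rangle \big ) \geq -4D.\]
We have $w \leq 0$ by (H1), and $f \geq -C$ by (H5). This implies
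\[\EE (R_+ v^2) \leq 4D + C \, \tau^{-1} I.\]
Using (\ref{barrier}), we obtain
\[\frac{dI}{dt} = -2D + \frac{1}{4} \, \EE (R_+ v^2) \leq -D + C \, \tau^{-1} I.\]
Suppose that $\EE u \leq \alpha\gamma$, where $\gamma \in (0,1)$. Then $\{v>0\}$ has measure at most $\gamma$. The logarithmic Sobolev inequality and Jensen's inequality give $I \log \gamma^{-1} \leq 4\tau D$. Hence, we can fix $\gamma=\gamma(n)$ so that
\[\frac{d}{dt} \, \frac{I}{\tau} \leq -\frac{D}{2\tau}, \qquad \EE (R_+ v^2) \leq 5D\]
as long as $\EE u \leq \alpha\gamma$. Since $\EE R_+ \leq C\tau^{-1}$, it follows that
\[\frac{d}{dt} \, \EE u = \frac{1}{8} \, \EE (R_+ v) \leq C \, \Big ( \frac{D}{\tau} \Big )^{\frac{1}{2}}.\]
By the Cauchy-Schwarz inequality, $\EE u$ increases by at most $C \, I(t_0)^{1/2}$ during this time. By Lemma \ref{tied}, the initial values of $\EE u$ and $I$ are as small as we wish if $\Lambda$ and $i$ are large. The inequality $\EE u \leq \alpha\gamma$ then persists for all $t<0$. Letting $t \to 0$ gives $u(y_i) \leq \alpha\gamma$. \\

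\begin{proposition}
\label{pinched}
For $i$ large, we have $\Rm(y_i) \in \mathcal{C}$. Moreover, $R(y_i) \to \infty$.
\end{proposition}

\textbf{Proof.}
Since $R$ is a supersolution, Lemma \ref{tied} gives $R(y_i) \geq \frac{m}{2\tau}-o(1)$ for each $\tau>0$. This proves the second statement.

If $i$ is large, then every point $z$ with $u_0(z) \leq 1$ has the following properties:
\begin{itemize}
\item[(a)] If $t_z \leq -\frac{1}{2}$, then $\Rm(z) \in \mathcal{C}$.
\item[(b)] If $t_z \geq -1$, then $\rho_z(s) = \frac{1}{2}$ for some $s \in (0,4)$.
\item[(c)] $\WW_z(28\delta^{-1}) \geq -\omega-\frac{\varepsilon_0}{2}$.
\end{itemize}
It suffices to check this for a tied sequence $z_i$. In case (a), Lemma \ref{tied}(i) with $t=t_{z_i}$ shows that $z_i$ stays in a bounded part of the cylinder, whose curvature lies in the interior of $\mathcal{C}$. In case (b), the same statement with $t=-4$ gives $\rho_{z_i}(t_{z_i}+4) \geq \frac{3m}{4n}-o(1) > \frac{1}{2}$, while $\rho(\tau) \to 0$ as $\tau \to 0$. Property (c) follows from Lemma \ref{tied}(ii).

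We now fix a large $i$, and claim that $\Rm \in \mathcal{C}$ on $\{u<1\}$. By (a), this is true for $t \leq -\frac{1}{2}$. Since the curvature of the $i$-th flow is bounded, the numbers $s$ in (b) are bounded from below by some $s_0>0$. Suppose that the claim holds up to a time $t' \geq -\frac{1}{2}$. Let $y$ be a point with $u(y)<1$ and $t'<t_y \leq t'+s_0 \, n^{-1/2}$. We move $y$ to time $0$ and rescale so that $\rho_y(1)=\frac{1}{2}$, using (b). Then assumption (i) in Proposition \ref{step} is satisfied. Since $u_0 \leq \min\{u,2\}$, we have $u_0 \leq 2p$, so assumption (ii) follows from (c). Therefore, $\Rm(y) \in \mathcal{C}$. The claim follows after finitely many steps, and it applies to $y_i$ by Lemma \ref{small}. \\

\section{Proof of Theorem \ref{main.theorem}}

Let $\mathcal{A}$ be the set of all limits of $n \, \Rm(y_i)/R(y_i)$, taken in arbitrary orthonormal frames and along arbitrary sequences of $\varepsilon_i$-cylindrical points with $\varepsilon_i \to 0$. By Proposition \ref{pinched}, $\mathcal{A}$ is a compact subset of $\mathcal{C} \cap \{R=n\}$. It suffices to show that every element of $\mathcal{A}$ is a nonnegative operator.

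In an evolving orthonormal frame, we have $\square \Rm = Q(\Rm)$, where $Q$ is given by (\ref{Q}). For a convex function $G$, let $G'(S)$ denote its one-sided derivative at $S$ in the direction $Q(S)$.

\begin{lemma}
\label{touching}
Let $G$ be convex, $O(n)$-invariant, and positively homogeneous of degree $1$. Suppose that $G \leq 0$ on $\mathcal{A}$, and $G'<0$ on $\mathcal{A} \cap \{G=0\}$. Then $G<0$ on $\mathcal{A}$.
\end{lemma}

\textbf{Proof.}
The function $G'$ is upper semicontinuous. Hence, there exist $\gamma>0$ and a conical neighborhood $\mathcal{U}$ of $\mathcal{A}$ such that
\[(G+\gamma R)' \leq -\gamma \, (G+\gamma R)^2 \qquad \text{on } \mathcal{U} \cap \{G+\gamma R>0\}.\]
Consider a sequence $y_i$ as in Section \ref{cylindrical}. By Lemma \ref{tied}(iii), we have $\Rm \in \mathcal{U}$ on $\{u_0 \leq 1\}$ if $i$ is large. On this set, the function $v = (G(\Rm)+\gamma R)_+$ satisfies $\square v \leq -\gamma v^2$ in the viscosity sense.

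For $t \in [-1,0]$, let $\varphi = 1+t-u_0$. Then $\varphi \leq 1$, $\square \varphi=1$, $|\nabla \varphi| \leq C$, and $\varphi \leq 0$ at time $-1$. The maximum principle, applied to the bounded function $\varphi_+^2 \, v$, gives $\varphi_+^2 \, v \leq C\gamma^{-1}$. Since $\varphi(y_i) \geq \frac{1}{2}$ and $R(y_i) \to \infty$, we conclude that $G(\Rm(y_i)) \leq (-\gamma+o(1)) \, R(y_i)$. \\

We apply Lemma \ref{touching} to two continuous families of functions. In each case, the set of parameters for which $G \leq 0$ on $\mathcal{A}$ is closed, and the lemma shows that it is open.

First, let $G_\sigma = |W| - \sigma n^{-2} R$, where $6k \leq \sigma \leq n^2$. On $\mathcal{A}$, we have $|E|^2 \leq k+\frac{1}{2}$ and $|W| \leq \frac{1}{5}$. In particular, $G_{n^2} \leq 0$. If $G_\sigma=0$ at a point of $\mathcal{A}$, then (\ref{system}) gives
\[G_\sigma' \leq 5 \, |W|^2 + \frac{|E \wedge E|}{n-2} - \frac{2\sigma}{n} \leq \frac{5k-\sigma}{n} < 0.\]
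Consequently,
\begin{equation}
\label{apriori}
|E|^2 \leq k+\frac{1}{2}, \qquad |W| \leq \frac{6k}{n} \qquad \text{on } \mathcal{A}.
\end{equation}

Second, let $\mathcal{G}$ and $\ell_\beta$ be defined as in the appendix, and let $G_\beta = \mathcal{G} \circ \ell_\beta^{-1}$ for $0 \leq \beta \leq \beta_1$. By (\ref{apriori}) and Proposition \ref{family}, we have $G_{\beta_1} \leq 0$ on $\mathcal{A}$, and $G_\beta'<0$ on $\mathcal{A} \cap \{G_\beta=0\}$ for each $\beta>0$. It follows that $G_\beta \leq 0$ on $\mathcal{A}$ for all $\beta \in [0,\beta_1]$. Since $\ell_0$ is the identity, and $\mathcal{G}(S) \leq 0$ implies $S \geq 0$, this proves Theorem \ref{main.theorem}.

\section{Proof of Theorems \ref{ancient} and \ref{singularity}}

Suppose that a sequence of flows with $R \geq -o(1)$, together with the conjugate heat kernels based at points $y_i$ at time $0$, converges smoothly to the cylinder and its Gaussian measure. Suppose also that the initial times tend to $-\infty$. We claim that $y_i$ is $\varepsilon_i$-cylindrical with $\varepsilon_i \to 0$. Only the entropy bound needs an argument. Fix $\tau$, and split $\EE f$ into the integrals over a large compact part of the cylinder and over its complement. The first integral converges to a number close to $\overline{\NN}+\frac{n}{2}$. The complement has small measure, and $f \geq \NN_{y_i}(\tau)-C$ there by (H5). Hence, $\liminf \NN_{y_i}(\tau) \geq \overline{\NN}$, and the claim follows by a diagonal argument.

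In the setting of Theorem \ref{ancient}, we apply this to the blow-down sequence at the given base point. By (H4), any other fixed point $z$ is tied to the base point along this sequence. By Lemma \ref{tied}, $z$ is $\varepsilon$-cylindrical for every $\varepsilon>0$, and $\NN_z \geq \overline{\NN}$ on all scales. Theorem \ref{main.theorem} gives $R>0$ and $\Rm \geq 0$. The entropy bound implies that the flow is $\kappa$-noncollapsed on all scales \cite{Bamler1}. This proves Theorem \ref{ancient}.

Finally, suppose that Theorem \ref{singularity} fails for some $\gamma$. Let $r_i \to 0$ be scales along which $\nu_t$ converges to the cylinder, and let $z_i$ be a point which violates the conclusion for $r=r_i$. Among the kernels which converge to $\nu_t$, we can choose one for each $i$, based at a point $y_i$ with $t_*-t_{y_i} = o(r_i^2)$, so that these kernels also converge to the Gaussian measure after rescaling by $r_i^{-2}$. The points $y_i$ are $\varepsilon_i$-cylindrical with $\varepsilon_i \to 0$. The bound for the Wasserstein distance implies that $z_i$ is tied to $y_i$. By Lemma \ref{tied}(iii) and Theorem \ref{main.theorem}, we have $\Rm \geq -\gamma R$ at $z_i$ for $i$ large. This is a contradiction.

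\appendix

\section{Some properties of the Hamilton ODE}

For an algebraic curvature tensor $S$ on $\mathbb{R}^n$, let
\begin{equation}
\label{Q}
Q(S)_{ijkl} = S_{ijpq} \, S_{klpq} + 2 \, S_{ipkq} \, S_{jplq} - 2 \, S_{iplq} \, S_{jpkq}.
\end{equation}
Note that $|Q(S)| \leq 5 \, |S|^2$. We write
\[(A \wedge B)_{ijkl} = A_{ik} B_{jl} - A_{il} B_{jk} - A_{jk} B_{il} + A_{jl} B_{ik},\]
so that $S = \frac{R}{2n(n-1)} \, g \wedge g + \frac{1}{n-2} \, E \wedge g + W$. In these components, the equation $S'=Q(S)$ reads (cf. \cite{Huisken}, \cite{Bohm-Wilking})
\begin{equation}
\label{system}
\begin{aligned}
R' &= \tfrac{2}{n} \, R^2 + 2 \, |E|^2, \\
E'_{ik} &= 2 \, W_{ijkl} \, E_{jl} + \tfrac{2(n-2)}{n(n-1)} \, R \, E_{ik} - \tfrac{4}{n-2} \, \big ( E^2 - \tfrac{1}{n} \, |E|^2 \, g \big )_{ik}, \\
W' &= Q(W) + \tfrac{1}{n-2} \, (E \wedge E)_W.
\end{aligned}
\end{equation}
The subscript $W$ denotes the Weyl part. We have $|E \wedge E|^2 = 8 \, (|E|^4-\tr \, E^4)$ and $\langle W,E \wedge E \rangle = 4 \, W_{ijkl} \, E_{ik} \, E_{jl}$.

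\begin{proposition}
\label{cone}
Given $K$, there exists $C(K)$ such that the following holds for $n \geq C(K) \, k^4$. The curvature tensor of $\mathbb{R}^k \times S^m$ lies in the interior of $\mathcal{C}$. Moreover, if $|S| \leq K$, $R \geq \frac{n}{5}$, and $\mathcal{P} \geq -n^{-3}$, then $\mathcal{P}' \leq \sqrt{n} \, \mathcal{P}_+ - n^{-3}$.
\end{proposition}

\textbf{Proof.}
Let $Z^2 = |E|^2+\frac{n-2}{2} \, |W|^2$, $\zeta = nZ/R$, and $\zeta_0^2 = k+\frac{1}{2}$. The cylinder with $R=n$ has $|E|^2 = \frac{kn}{m}$. Its Weyl tensor is the Weyl part of $\frac{n}{2m(m-1)} \, \pi \wedge \pi$, where $\pi$ is the projection onto $\mathbb{R}^k$. Hence, $\zeta^2 = k+O(k^2/n)$, which proves the first statement.

By (\ref{system}),
\begin{equation}
\label{Z}
ZZ' = \langle W,E \wedge E \rangle + \tfrac{n-2}{2} \, \langle Q(W),W \rangle + \tfrac{2(n-2)}{n(n-1)} \, R \, |E|^2 - \tfrac{4}{n-2} \, \tr \, E^3.
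\end{equation}
In particular, $Z' \leq C \, |S| \, Z$. We distinguish two cases.

\textit{Case 1:} Suppose that $\zeta^2 \geq \zeta_0^2+\frac{1}{8}$. Then $Z \leq Ck \, \mathcal{P}$. Therefore, $\mathcal{P}' \leq CKk \, \mathcal{P} - 2\zeta_0 \, n^{-2} R^2$, which gives the assertion.

\textit{Case 2:} Otherwise, our assumptions imply that $|\zeta^2-\zeta_0^2| \leq \frac{1}{8}$. We normalize $R=n$ for the moment, and put $W_0 = \frac{1}{2(n-2)} \, E \wedge E$. Then $|W_0| \leq Ck/n$ and $|W|^2 \leq Ck/n$. We subtract
\[Z^2 R'/R \geq 2 \, |E|^2 + \tfrac{2}{n} \, |E|^4 + (n-2) \, |W|^2\]
from (\ref{Z}) and complete two squares. This gives
\begin{align*}
\zeta\zeta' &\leq -(n-2) \, |W-W_0|^2 - \frac{2}{n-2} \, |E+E^2|^2 + \frac{5n}{2} \, |W|^3 + \frac{Ck^2}{n^2} \\
&\leq -\frac{n}{2} \, |W-W_0|^2 - \frac{2}{n} \, |E+E^2|^2 + \frac{Ck^3}{n^2}.
\end{align*}
If $\frac{n-2}{2} \, |W|^2 \geq \frac{1}{8}$, the first term is at most $-c$. If not, then $|E|^2 \in [k+\frac{1}{4},k+\frac{5}{8}]$. Let $E_0$ be obtained by moving each eigenvalue of $E$ to the nearer of $0$ and $-1$. Then $|E_0|^2$ is an integer, so
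\[2 \, |E+E^2| \geq |E-E_0| \geq c \, k^{-1/2}.\]
In either case, $\zeta\zeta' \leq -\frac{c}{nk}$. Undoing the normalization, we obtain
\[\mathcal{P}' = \frac{R'}{R} \, \mathcal{P} + \frac{R}{n} \, \zeta' \leq CK \, \mathcal{P}_+ - \frac{c}{n \, k^{3/2}} \, \Big ( \frac{R}{n} \Big )^2,\]
and the assertion follows. \\

For vectors $e$ and $v$, let
\[Y_S(e,v) = S(e,\cdot,v,\cdot) - \frac{1}{n} \, \Ric_S(e,v) \, g.\]
This is a trace-free $2$-tensor. We define $\mathcal{G}(S)$ to be the maximum of the numbers
\[-S_{ijkl} \, \phi_{ij} \, \phi_{kl} \quad \text{and} \quad |Y_S(e,v)| - \tfrac{1}{2} \, n^{-3/4} \, \big ( \Ric_S(e,e)+\Ric_S(v,v) \big ),\]
where $\phi$ ranges over unit two-forms and $|e|^2+|v|^2=1$. The function $\mathcal{G}$ is convex, $O(n)$-invariant, and positively homogeneous of degree $1$.

Let $\beta_1 = 1-\frac{1}{100k}$. For $\beta \in [0,\beta_1]$, we put $b = -\frac{\beta}{n-2}$ and $2a = 2b+(n-2) \, b^2$. Let $\ell_\beta$ be the linear map which multiplies the scalar part of a curvature tensor by
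\[\mu = 1+2(n-1)a = (1-\beta)^2+O(n^{-1}),\]
multiplies the trace-free Ricci part by $1+(n-2)b = 1-\beta$, and fixes the Weyl part. For this choice of $a$, the formula of B\"ohm and Wilking (\cite{Bohm-Wilking}, Theorem 2) becomes
\begin{equation}
\label{BW}
\hat{S} := \ell_\beta^{-1} \, Q(\ell_\beta S) = Q(S) + 2a \, \Ric \wedge \Ric + H \wedge g,
\end{equation}
where $\Ric = \Ric_S$ and
\[H = 2b^2 \, E^2 + \frac{b^2 \, \big ( 2(1-2b) - n(n-2) \, b^2 \big )}{n\mu} \, |E|^2 \, g \geq 2b^2 \, E^2.\]

\begin{proposition}
\label{family}
Let $n \geq (2k)^N$, and suppose that $\ell_\beta S$ has scalar curvature $n$ and satisfies (\ref{apriori}). If $\beta=\beta_1$, then $\mathcal{G}(S)<0$. If $0<\beta \leq \beta_1$ and $\mathcal{G}(S) \leq 0$, then $\mathcal{G}(\hat{S})<0$.
\end{proposition}

Since $\mathcal{G}$ is subadditive, the derivative of $\mathcal{G} \circ \ell_\beta^{-1}$ in the direction $Q(\ell_\beta S)$ is at most $\mathcal{G}(\hat{S})$. \\

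\textbf{Proof.}
In this proof, $C$ and $c^{-1}$ are bounded by fixed powers of $2k$. We rescale $S$ so that $R=n$. Then $\Ric=g+E$, and
\[|E| \leq 2 \, (1-\beta) \, \sqrt{k+\tfrac{1}{2}}, \qquad |W| \leq 12 \, (1-\beta)^2 \, \frac{k}{n}.\]
It follows that $S$ has operator norm at most $C/n$ on two-forms, and $|Y_S(e,v)| \leq Cn^{-1} |e| \, |v|$. For $\beta=\beta_1$, the scalar part dominates, so $S>0$ and $\Ric \geq \frac{1}{2} \, g$. This proves the first statement.

Suppose now that $\beta>0$ and $\mathcal{G}(S) \leq 0$. We write $Y=Y_S$ and $\|e\|^2 = \Ric(e,e)$. Rescaling $e$ and $v$ in the definition of $\mathcal{G}$, and using $0 \leq S \leq C/n$, we obtain
\begin{equation}
\label{rows}
|Y(e,v)| \leq n^{-3/4} \, \|e\| \, \|v\|, \qquad |S(e,\cdot,\cdot,\cdot)|^2 \leq C n^{-1} \, \|e\|^2.
\end{equation}

\textit{Step 1:} The Ricci tensor of $Q(S)$ takes the value $2 \, \|e\|^2 + 2 \, \langle Y(e,e),E \rangle$ on $(e,e)$. The Ricci tensor of $\Ric \wedge \Ric$ is $2n \, \Ric - 2 \, \Ric^2$. Since $1+2na \geq c$, we conclude that
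\begin{equation}
\label{ric.hat}
\Ric_{\hat{S}} \geq c \, \Ric + 2(n-2) \, b^2 \, E^2 \geq c \, (\Ric + nb^2 \, g).
\end{equation}
In the last step, we have used that $E^2 \geq \frac{1}{4}$ on each eigenspace where $\Ric<\frac{1}{2}$.

We next estimate $Y_{\hat{S}}(e,v)$. By (\ref{rows}), the first and third terms in (\ref{Q}) contribute at most $Cn^{-1} \|e\| \, \|v\|$. The second term equals
\[\tfrac{2}{n} \, \Ric(e,v) \, \Ric_{jl} + 2 \, S_{jplq} \, Y(e,v)_{pq},\]
and its trace-free part obeys the same bound. Indeed, $S$ acts on trace-free $2$-tensors with norm at most $Cn^{-1/2}$. The term $2a \, \Ric \wedge \Ric$ also contributes at most $Cn^{-1} \|e\| \, \|v\|$. Finally, $H \wedge g$ contributes at most $3 \, |H| \, |e| \, |v| \leq Cb^2 \, |e| \, |v|$. By (\ref{ric.hat}),
\[|Y_{\hat{S}}(e,v)| \leq Cn^{-1} \, \big ( \Ric_{\hat{S}}(e,e)+\Ric_{\hat{S}}(v,v) \big ).\]
As $\Ric_{\hat{S}}>0$, the second set of numbers in the definition of $\mathcal{G}(\hat{S})$ is negative.

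\textit{Step 2:} It remains to show that $\hat{S}>0$. Let $e_1,\hdots,e_n$ be an orthonormal eigenbasis of $\Ric$, with eigenvalues $\lambda_i \geq 0$. For $2$-tensors $\phi$ and $\psi$, we put
\[\|\phi\|^2 = \sum_{i,j} \lambda_i \, \lambda_j \, \phi_{ij}^2, \qquad \mathcal{B}(\phi,\psi) = \sum_{i,j,k,l} \phi_{ij} \, \psi_{kl} \, \langle Y(e_i,e_k),Y(e_j,e_l) \rangle.\]
The form $\mathcal{B}$ is symmetric. If $\phi$ is a two-form, then $(\Ric \wedge \Ric)(\phi,\phi) = 4 \, \|\phi\|^2$ and
\begin{equation}
\label{Q.phi}
Q(S)(\phi,\phi) = |S(\phi)|^2 + \tfrac{4}{n} \, \|\phi\|^2 + 4 \, \mathcal{B}(\phi,\phi).
\end{equation}
We claim that $|\mathcal{B}(\phi,\phi)| \leq Cn^{-5/4} \, \|\phi\|^2$.

Since $|E| \leq C$, at most $C$ indices satisfy $\lambda_i<\frac{1}{2}$. We remove the corresponding rows and columns of $\phi$. This writes $\phi$ as the sum of a two-form $\phi^0$ with $|\phi^0| \leq 2 \, \|\phi\|$ and at most $C$ tensors $e \otimes v$ with $\|e\| \, \|v\| \leq \|\phi\|$. For two tensors of the latter kind, (\ref{rows}) gives
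\[|\mathcal{B}(e \otimes v,e' \otimes v')| = |\langle Y(e,e'),Y(v,v') \rangle| \leq n^{-3/2} \, \|\phi\|^2.\]
Let $\phi^0_k$ denote the $k$-th row of $\phi^0$. Using both inequalities in (\ref{rows}), we obtain
\[|\mathcal{B}(e \otimes v,\phi^0)| \leq \Big ( \sum_k |Y(e,e_k)|^2 \Big )^{\frac{1}{2}} \Big ( \sum_k |Y(v,\phi^0_k)|^2 \Big )^{\frac{1}{2}} \leq Cn^{-5/4} \, \|\phi\|^2.\]
Finally, (\ref{system}) shows that the three components of $Q(S)$ differ from $\frac{1}{n} \, g \wedge g$, $\frac{2}{n} \, E \wedge g$, and $\frac{1}{n} \, E \wedge E$ by operators of norm at most $Cn^{-2}$. The sum of these tensors is $\frac{1}{n} \, \Ric \wedge \Ric$. Applying (\ref{Q.phi}) to $\phi^0$ therefore gives $|\mathcal{B}(\phi^0,\phi^0)| \leq Cn^{-2} \, |\phi^0|^2$. This proves the claim.

By (\ref{BW}) and (\ref{Q.phi}),
\[\hat{S}(\phi,\phi) \geq \Big ( \frac{4 \, (1+2na)}{n} - Cn^{-5/4} \Big ) \, \|\phi\|^2 + (H \wedge g)(\phi,\phi).\]
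The coefficient of $\|\phi\|^2$ is positive. If $E \neq 0$, then $H>0$; and if $E=0$, then $\|\phi\|=|\phi|$. In both cases, $\hat{S}(\phi,\phi)>0$ for $\phi \neq 0$.

\end{document}
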